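# The critical window for the vacant set of a random walk on a high-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Run a simple random walk on the torus $(\mathbb Z/N\mathbb Z)^d$, which has $n=N^d$ vertices. Let $\Gamma(t)$ be the subgraph induced by the vertices not yet visited at step $t$. The giant component of $\Gamma(t)$ is known to disappear at a time asymptotic to $u_*n$. We show that, for every sufficiently large fixed $d$, this transition has the Erdős–Rényi scaling. There is a time $t^*\sim u_*n$ such that the largest component has order $n^{2/3}$ whenever $t=t^*+O(n^{2/3})$, and has smaller order once $t-t^*\gg n^{2/3}$.

## 1 Introduction

A simple random walk moves on $\mathbb T=(\mathbb Z/N\mathbb Z)^d$ and deletes the vertices it visits. Let $\Gamma(t)$ be the graph that remains after $t$ steps, and let $C_1(t)$ be its largest component. How large is $C_1(t)$ at the moment when $\Gamma(t)$ falls apart, and how long does that moment last?

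Throughout, $d$ is fixed and $n=N^d\to\infty$. We write $X=O_p(a)$ if $X/a$ is tight, $X=\Theta_p(a)$ if $a/X$ is tight as well, and $X=o_p(a)$ if $X/a\to0$ in probability. We write $a\gg b$ if $a/b\to\infty$.

In the random graph $G_{n,p}$, the largest component has order $n^{2/3}$ when $np=1+O(n^{-1/3})$. Cooper and Frieze [9] found components of size $n^{2/3+o(1)}$ in the vacant set of a walk on a random regular graph. Their argument uses the randomness of the host graph: given its degree sequence, the vacant graph is uniformly distributed. On the torus all the randomness comes from the walk, and correlations decay only like $|x-y|^{2-d}$. We prove that the same scaling nevertheless holds.

**Critical window on the torus.** Let $u_*=u_*(d)$ be the critical level of random interlacements on $\mathbb Z^d$. By [11, Theorem 1.1], with probability $1-o(1)$ the size $|C_1(un)|$ is linear in $n$ for fixed $u<u_*$, and at most a power of $\log n$ for fixed $u>u_*$.

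**Theorem 1.** *There is a constant $d_0$ such that for every fixed $d\ge d_0$ there are times $t^*=t^*(N)\sim u_*n$ with the following properties.*

1. *If $t=t^*+O(n^{2/3})$, then $|C_1(t)|=\Theta_p(n^{2/3})$.*
2. *If $t-t^*\gg n^{2/3}$, then $|C_1(t)|=o_p(n^{2/3})$.*
3. *If $t=t^*-s$ with $n^{2/3}\le s\le n^{3/4}$, then $|C_1(t)|=O_p(s)$.*

Some remarks on the statement:

- Part 1 holds for every value of the implied constant, and has no logarithmic corrections.
- Part 3 is only an upper bound. We do not prove that $|C_1(t)|\gg n^{2/3}$ as soon as $t^*-t\gg n^{2/3}$.
- The time $t^*$ is defined through an expected component size. We do not prove that $t^*=u_*n+O(n^{2/3})$.
- Our $d_0$ is very large. One expects the theorem for all $d>6$.

Section 2 replaces the walk by independent short loops. Section 3 gives three general inequalities. Section 4 shows that if vacant paths are not too numerous, then they split into nearly independent pieces. Section 5 uses this to improve the assumed bound on their number, removes the assumption by continuity, and proves Theorem 1.

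### 1.1 Previous work

The threshold on random regular graphs was found by Černý, Teixeira and Windisch [8] and by Cooper and Frieze [9]. Černý and Teixeira [7] obtained the critical window there, and Bhamidi and Sen [4] studied the scaling limit. These results on the window rely on the uniformity observed in [9].

The problem on the torus goes back to Benjamini and Sznitman [2]. It was developed through random interlacements by Sznitman [22] and by Teixeira and Windisch [23]. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira [11] proved that the transition is sharp. They asked for any quantitative form of it on the torus, even for large $d$. Theorem 1 gives one. Goswami and Pal [13] recently found the window for a different correlated model, the metric graph free field on expanders.

For independent percolation on high-dimensional tori, the analogue of Theorem 1 is due to Borgs, Chayes, van der Hofstad, Slade and Spencer [6], and the window was located by Heydenreich and van der Hofstad [15]. These works use the lace expansion of Hara and Slade [14] and the van den Berg–Kesten inequality. We use no lace expansion. For other recent approaches that avoid it, see [5, 12].

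Several ideas below are borrowed.

- The definition of the centre of the window and the final second moment argument follow [6].
- The differential inequality and the tree bounds are modelled on Aizenman and Newman [1], and the continuity argument on [14]. Passing from the susceptibility to paths of bounded length is an argument of Sapozhnikov [20].
- Lemma 3 uses the splitting method of van den Berg and Kesten [3] and McDiarmid [18].
- Lemma 4 adapts an argument of Hutchcroft [16].
- Lemma 5 uses the fact that a large Fourier spectrum has large additive energy, as in Shkredov [21].
- The entropy argument in Section 5.2 is that of Dewan and Muirhead [10] and Hutchcroft [17].

## 2 Independence

The letters $C,c$ denote positive absolute constants, while $C_d,c_d$ may depend on $d$. In Section 4 we fix a constant $A$, large compared with every $C$. We then take $d$ large in terms of $A$, and $N$ large in terms of $d$.

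Let $P$ be the step distribution of the walk and $\delta$ the point mass at $0$. The lazy walk has step distribution $Q=(\delta+P)/2$. Powers of $P$ and $Q$ are convolution powers. Put
$$L=2N^7,\qquad g=\sum_{s=0}^LP^s,\qquad g(K,K')=\sum_{x\in K,\,y\in K'}g(x-y).$$

We use the following standard estimates. Uniformly for $s\ge N^3$ we have $Q^s=(1+o(1))/n$ and $P^s\le C_d/n$. The probability $P^s(0)$ exceeds the return probability $r_s$ on $\mathbb Z^d$ by at most $C_d/n$. Also $\sum_s(s+1)^3r_s\to1$ as $d\to\infty$, and pairing opposite steps gives $r_{2t}\le(t/d)^t$. Hence, for $1\le t\le d$,
$$\|g\|_2\le\|g*g\|_2\le2,\qquad \|P^t\|_2\le(t/d)^{t/2},\qquad P^t*g\le P^t*g*g\le2(t/d)^{t/2}.\tag{1}$$
Using also $P^3(0)=0$ and $P*g\le2g$, we obtain
$$g\le\delta+5/d,\qquad P^3*g(0)\le Cd^{-2},\qquad g(x)\le4d\,g(x')\ \text{ for adjacent }x,x'.\tag{2}$$

A *loop* is a stationary lazy walk of $L$ steps, conditioned to end where it starts. Any $L-N^3$ consecutive steps of a loop have density $1+o(1)$ with respect to the stationary lazy walk. Counting last visits, we see that the expected range of a loop has size $L/a_N$, where $1\le a_N\le4$.

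For $K\subseteq\mathbb T$, let $\mathrm{Big}(K)$ be the union of the components of $\mathbb T\setminus K$ with at least $n^{1/2}$ vertices. Let $\mathrm{Big}^*(K)$ be this set if its size is at most $n^{0.9}$, and the symbol $\infty$ otherwise.

**Lemma 2.** *Let $J\le n$. Let $K$ be the range of a stationary lazy walk of $(J+1)L$ steps. Let $K'$ be the union of the ranges of a stationary lazy walk of $L$ steps and $J$ loops, all independent. Then $\mathrm{Big}^*(K)$ and $\mathrm{Big}^*(K')$ are at total variation distance $o(1)$.*

*Proof.* We repeatedly replace the last $L$ steps of the walk by a loop, and show that each replacement costs $O(n^{-2})$.

Condition on the loops already made and on all but the last $2L$ steps of the walk. Let $K_0$ be the set they cover, $z$ the current position, and $S=\mathrm{Big}(K_0)$. Let $X$ be the range of $2L$ steps from $z$. Let $X'$ be the union of the ranges of $L$ steps from $z$ and a new loop.

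Deleting $X$ or $X'$ from $S$ creates at most $CdL$ small components. So if $|S|>2n^{0.9}$, both outcomes are $\infty$. Otherwise it suffices to compare $X\cap S$ with $X'\cap S$.

Divide time into blocks of $N^3$ steps. Given a lazy walk up to the start of one block, the next block meets $S$ with probability at most $n^{-0.09}$. Apply this to the walks and to each half of the loop. It follows that each of $X\cap S$ and $X'\cap S$ has more than $N^4$ elements with probability at most $C(2Ln^{-0.09})^{cN}=O(n^{-2})$.

For $F\subseteq S$, let $Q_F$ be the lazy transition matrix restricted to $\mathbb T\setminus F$. Let $\mu$ be its top eigenvalue, with unit eigenvector $\phi$. By interlacing, all other eigenvalues lie in $[0,1-c_dN^{-2}]$. Now
$$\Pr(X\cap F=\emptyset)=(Q_F^{2L}\mathbf 1)(z),\qquad \Pr(X'\cap F=\emptyset)=(Q_F^{L}\mathbf 1)(z)\,\frac{\operatorname{tr}Q_F^L}{\operatorname{tr}Q^L}.$$
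Both expressions equal $\mu^{2L}\phi(z)\langle\phi,\mathbf 1\rangle+O(e^{-c_dN^5})$. By inclusion–exclusion, the total discrepancy over all intersections of size at most $N^4$ is $O((2n)^{N^4}e^{-c_dN^5})=O(n^{-2})$. ∎

## 3 Vacancy probabilities

Until Section 5.2 we work with a Poisson process $\omega$ of subsets of $\mathbb T$, called *obstacles*. Let $\nu$ be $a_Nn/L$ times the law of the range of a loop. Then $\nu(e\ni x)=1$. Considering the shorter arc between two visits gives $\nu(e\ni x,y)\le20g(x-y)$.

The intensity of $\omega$ is
$$\rho=u\nu+\lambda\sum_x\delta_{\{x\}},\qquad \log d\le u\le2\log d+1,\quad 0\le\lambda\le2\log d.$$
The singletons serve only to start a continuity argument. A set is *vacant* if no obstacle meets it. A vertex is vacant with probability $p=e^{-u-\lambda}\in[d^{-5},d^{-1}]$.

We use two standard facts. Decreasing functions of $\omega$ are positively correlated (Harris's inequality). If vertices are examined one at a time, the obstacles that miss the examined set remain a Poisson process.

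The *overlap* of two sets is
$$\kappa(K,K')=\rho(e\text{ meets both }K\text{ and }K')\le C\log d\cdot g(K,K').\tag{3}$$
Adding one vertex to $K$ increases it by at most $\log(1/p)$.

Paths are self-avoiding, and the *length* of a path is its number of vertices. By (2) and the Bonferroni inequality, for $|K|,\ell\le d^{1/3}$,
$$p^{|K|}\le\Pr(K\text{ vacant})\le2p^{|K|},\qquad \sum_{\gamma:0\to x,\ |\gamma|=\ell}\Pr(\gamma\text{ vacant})\le2p(2dp)^{\ell-1}P^{\ell-1}(x).\tag{4}$$

The next lemma replaces the van den Berg–Kesten inequality.

**Lemma 3.** *Let $\mathcal F$ be a family of tuples $(K_1,\dots,K_k)$, each with $\sum_{i<j}\kappa(K_i,K_j)\le\kappa$. Let $\omega_1,\dots,\omega_k$ be independent copies of $\omega$. Then*
$$\Pr(\text{some tuple is vacant in }\omega)\le e^{\kappa}\Pr(\text{some tuple has }K_i\text{ vacant in }\omega_i\text{ for all }i).$$

*Proof.* Let $q_e$ be the probability that the obstacle $e$ is absent. For a given tuple, put $I_e=\{i:e\cap K_i\ne\emptyset\}$. Consider two possible requirements at $e$. The first is that $e$ is absent from $\omega_1,\dots,\omega_{|I_e|}$. The second is that $e$ is absent from $\omega_i$ for every $i\in I_e$.

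Changing from the first requirement to the second at one $e$ cannot lower the probability that some tuple meets all its requirements. Indeed, condition on the other obstacles, and let $r$ be the least $|I_e|$ among the tuples that meet their other requirements. The conditional probability is $q_e^r$ before the change, and at least $q_e^r$ after it.

Finally, given a tuple that is vacant in $\omega_1$, it meets the first requirement everywhere with probability $\prod_eq_e^{(|I_e|-1)_+}\ge e^{-\kappa}$. ∎

Let $B(x,\ell)$ be the set of ends of vacant paths from $x$ of length at most $\ell$.

**Lemma 4.** *If $\mathbf E|B(0,\ell)|\le\ell$, then $\Pr(|B(0,\ell)|\ge(d\ell)^{21})\le e^{-(d\ell)^2}$.*

*Proof.* We use the OSSS inequality [19]. If $f,h$ are Boolean functions of independent bits, and an algorithm for $h$ reads bit $e$ with probability $\delta_e$, then
$$\operatorname{Cov}(f,h)\le\sum_e\delta_e\Pr(\text{resampling }e\text{ changes }f).$$

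Put $y=d\ell$, and let $\Lambda$ be the ball of radius $\ell$ about $0$ in $\mathbb T$. Our bits record which traces $e\subseteq\Lambda$ of obstacles are present. Projecting the walk onto ten coordinates gives $g(\{x\},\Lambda)\le Cd(2\ell+1)^{10}\le y^{11}$ for all $x$. By the Markov property, applied to each half of a loop, the traces with more than $y^{15}$ vertices have total intensity at most $Cu|\Lambda|e^{-cy^4}\le e^{-y^3}$.

Use the intensity $t\rho$, where $1\le t\le1+1/y$. Let $f$ be the indicator of $|B(0,\ell)|\ge y^{20}$, and let $F(t)=\mathbf Ef$. Mark each vertex of $\Lambda$ independently with probability $y^{-20}$. Let $h$ indicate that $B(0,\ell)$ contains a mark. Averaged over the marks, $\operatorname{Cov}(f,h)\ge F/2$.

Compute $h$ by exploring $B(x,\ell)$ inside $\Lambda$ for each marked $x$. Each vertex is examined with probability at most $3y^{-19}$. So $\delta_e\le3y^{-4}$ on average when $|e|\le y^{15}$. Russo's formula gives $F\le-Cy^{-4}F'+Ce^{-y^3}$, and hence $F(1+1/y)\le Ce^{-cy^3}$.

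When $t$ increases from $1$ to $1+1/y$, each vertex of $B(0,\ell)$ stays in it with probability at least $3/4$. Thus at least half of them stay with probability at least $1/2$. The lemma follows. ∎

Call a function on $\mathbb T$ *symmetric* if it is invariant under permutations and sign changes of the coordinates.

**Lemma 5.** *If $\mu\ge0$ is symmetric, then*
$$\|\mu*P*\mu\|_2\le9d^{-1/8}\|\mu\|_1\|\mu\|_2+2n^{-1/2}\|\mu\|_1^2.$$

*Proof.* Assume $\|\mu\|_1=1$, and put $\varepsilon=d^{-1/8}$. Let $\phi(\xi)=d^{-1}\sum_i\cos\xi_i$ be the Fourier transform of $P$. Let $\Omega$ be the set of frequencies with $|\hat\mu|>\varepsilon$ and $\varepsilon<|\phi|<1$. By Parseval's identity,
$$\|\mu*P*\mu\|_2^2\le\varepsilon^2\|\mu\|_2^2+(|\Omega|+2)/n.$$

Let $E$ be the number of quadruples in $\Omega$ with sum zero, and put $F(x)=\sum_{\xi\in\Omega}\operatorname{sgn}\hat\mu(\xi)e^{i\xi\cdot x}$. Hölder's inequality gives
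$$\varepsilon^4|\Omega|^4\le\langle\mu,F\rangle^4\le\|\mu\|_{4/3}^4\|F\|_4^4\le\|\mu\|_2^2\,nE.$$
Choosing the member of a quadruple with the largest $|\phi|$, we see that $E$ is at most four times the number of $(a,b,c)\in\Omega^3$ with
$$|\phi(a+b+c)|\ge\max(|\phi(a)|,|\phi(b)|,|\phi(c)|).$$

Apply independent uniform signed permutations to $b$ and $c$. This preserves $\Omega$. Expanding $\cos(a_i+b_i)$ shows that $\phi(a+b)$ has mean $\phi(a)\phi(b)$ and variance at most $(1-\phi(a)^2)(1-\phi(b)^2)/(d-1)$.

Put $m=|\phi(a)\phi(b)\phi(c)|<1$. Applying the last fact twice, $\phi(a+b+c)$ has mean $\pm m$ and variance at most $8(1-m)^2/(d-1)$. The maximum above exceeds $m$ by at least $\varepsilon(1-m^{2/3})\ge\frac23\varepsilon(1-m)$. Chebyshev's inequality now gives $E\le80|\Omega|^3/(\varepsilon^2d)$. Therefore $|\Omega|\le80\varepsilon^2n\|\mu\|_2^2$. ∎

## 4 The structure of vacant paths

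### 4.1 Regular paths

Put
$$s_0=\lceil d^{1/100}\rceil,\qquad M=\lceil n^{50/A}\rceil,\qquad\theta=1/\log d.$$
By our choice of constants, every factor $M^C$ or $L^C$ below is at most $n^{0.0001}$.

In a path $\gamma=(\gamma_0,\gamma_1,\dots)$, a pair $i<j$ is *tight* if $s_0\le j-i\le M$ and $g(\gamma_j-\gamma_i)>(j-i)^{-3}$. An edge is *free* if it does not lie between the members of any tight pair. A *knot* is a path with no free edge. Deleting the free edges splits $\gamma$ into knots, each of length $1$ or greater than $s_0$.

Call $\gamma$ *regular* if its knots have length less than $M/100$ and
$$\mathcal E(\gamma):=\sum_{j-i>M}g(\gamma_j-\gamma_i)\le5\theta.$$
Subpaths of regular paths are regular, and so are all paths of length less than $M/100$. If a free edge splits a regular path into $\gamma'$ and $\gamma''$, then
$$g(\gamma',\gamma'')\le\frac{5s_0^2}d+\sum_{s\ge s_0}s^{-2}+5\theta\le6\theta,\qquad\text{so}\qquad\kappa(\gamma',\gamma'')\le C.\tag{5}$$

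Let $\mathcal C(x)$ be the set of ends of vacant regular paths from $x$, and let $\mathcal C=\mathcal C(0)$. Put
$$\tau(x)=\Pr(x\in\mathcal C),\qquad\chi=\mathbf E|\mathcal C|.$$
Define $\chi_\ell$ like $\chi$, using only paths of length at most $\ell$. Put $\ell_i=(3/2)^i$, and define $\sigma_i$ like $\tau$, using only lengths in $[\ell_i,\ell_{i+1})$. Throughout this section we assume
$$\chi_\ell\le d^{-0.98}\ell\qquad\text{for all }\ell\ge1.\tag{H}$$

We need two auxiliary kinds of set. A *tangle* of length $\ell$ is a path of that length with at least $\ell/4$ consecutive edges that are not free.

Let $D(\ell)=\{x:g(x)>\ell^{-3}\}$, so that $|D(\ell)|\le4\ell^6$ by (1). A *circuit* of length $\ell$ is a cyclic sequence of $\ell$ distinct vertices. Consecutive vertices are adjacent except at up to two *gaps*, where their difference lies in $D(\ell^{20})+D(\ell^{20})$.

The *density* of a translation invariant family of sets is the probability that $0$ lies in a vacant member.

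**Lemma 6.** *Assume (H).*

*(a) For $s_0\le\ell\le3M$, circuits of length $\ell$ have density at most $\ell^{-A}+n^{-0.998}$.*

*(b) For $s_0\le\ell\le3M$, tangles of length $\ell$ have density at most $\ell^{-A/30}+n^{-0.997}$.*

*(c) Let $\ell_i\ge s_0$ and $h_i=\min(\ell_i,\chi^2/\ell_i)$. Then $\sigma_i=\sigma_i'+\sigma_i''$ for nonnegative symmetric functions satisfying*
$$\|\sigma_i'\|_2\le\ell_i^{-40A}+\frac{d^2h_i}{\sqrt n},\qquad\|\sigma_i'\|_\infty\le\ell_i^{-40A}+\frac{d^6h_i}n,\qquad\|\sigma_i''\|_1\le\ell_i^{-A/40}+n^{-0.996}.$$

*(d) If $2dp\le d^{-1/3}$, then $\chi\le1$.*

### 4.2 Proof of Lemma 6

**Counting nearby vertices.** Fix $s_0\le\ell\le3M$, so that $d\le\ell^{100}$. A *jump* is a displacement by a unit vector or by an element of $D(\ell^{20})+D(\ell^{20})$. A *run* takes $x$ to a vertex of $B(x,\lfloor\ell/1000\rfloor)$.

Let $R(x)$ be the set reached from $x$ by at most $10^4$ jumps and runs. It contains every vacant path or circuit through $x$ of length at most $\ell$. Also $y\in R(x)$ if and only if $x\in R(y)$.

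A bounded number of jumps and runs from $0$ always stays in a fixed set of size $d^{C\ell}$. By (H) and Lemma 4, every vertex of this set has at most $\ell^C$ possible runs, except with probability $e^{-d\ell^2}$. So for every event $\mathcal A$ and every $j\le10$,
$$\mathbf E(|R(0)|^j;\mathcal A)\le\ell^C\Pr(\mathcal A)+e^{-\ell}.\tag{6}$$
By translation invariance, (6) with $j=1$ also bounds the probability that the translate of $\mathcal A$ to some $y\in R(0)$ occurs.

**Short lengths.** Let $\ell\le d^{1/4}$. Choose the gaps of a circuit and use (1) and (4). The density of circuits is then at most $\ell^C2^\ell(\ell/d)^{(\ell-2)/2}\le e^{-\ell}$. A tangle contains a circuit of length greater than $s_0$, so (6) gives (b). If $\ell_i\le d^{1/4}$, then (1) and (4) give $\|\sigma_i\|_2\le e^{-\ell_i}$, and we take $\sigma_i''=0$.

For $\ell>d^{1/4}$ we use induction, with $m=\lceil\ell^{1/20}\rceil$. Part (a) at $\ell$ uses only lengths up to $20m$. Part (b) also uses (a) up to $\ell$. Part (c) at $\ell_i$ uses (b) up to $\ell_{i+1}$, and (c) for smaller $i$.

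**Many rare sets.** Put $k=1600$. Let $\mathcal W$ be an invariant family of paths and circuits of length at most $20m$, with density $q$. We claim that the paths and circuits of length $\ell$ containing $m^8$ disjoint members of $\mathcal W$ have density at most
$$\ell^Cq^k+e^{-\ell}.\tag{7}$$

Let $O\ni0$ be such a path or circuit. Each of the disjoint members has a difference in $D(m)$ with at most $80m^7$ others. So we can select $W_1,\dots,W_k$ with no such differences between them.

Call two vertices *close* if their difference lies in $D(\ell)$. Let $W_0$ consist of the vertices of $O$ that are close to none of $W_1,\dots,W_k$. By (3), the sets $W_0,\dots,W_k$ have total overlap at most $1$.

We can order $W_1,\dots,W_k$ so that each $W_i$ is reached from $\{0\}\cup W_1\cup\dots\cup W_{i-1}$ by at most $10^4$ jumps and runs, with all runs inside $W_0$. To find the next set, follow $O$ from $0$ to a first vertex that is close to an unlisted set. Start from the last earlier vertex that is $0$ or is close to a listed set.

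By Lemma 3 we may let each $W_i$ be vacant in its own copy $\omega_i$. Define $R_i$ from $\omega_i$, and put $U_0=\{0\}$ and $U_i=R_i(R_0(U_{i-1}))$. Then $R_0(U_{i-1})$ must meet a member of $\mathcal W$ that is vacant in $\omega_i$. This set is determined by $\omega_0,\dots,\omega_{i-1}$, and outside the exceptional events above it has size at most $\ell^C$. This proves (7).

**Proof of (a).** A path with length in $[\ell_i,\ell_{i+1})$ is *heavy* if the difference $x$ of its ends satisfies $\sigma_i(x)>2(\ell_i^{-40A}+n^{-0.999})$. Otherwise it is *light*. For heavy paths of length in $[m,3m]$, part (c) gives $\sigma_i(x)\le2\sigma_i''(x)$.

Let $\mathcal W$ consist of these heavy paths and the circuits with length in $[m,20m]$. By induction and (6), its density is at most $\ell^C(m^{-A/40}+n^{-0.996})$. By (7), circuits of length $\ell$ containing $m^8$ disjoint members have density at most $\ell^C(\ell^{-2A}+n^{-2})$.

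Let $O$ be any other circuit of length $\ell$. Mark the vertices of a maximal disjoint family of members of $\mathcal W$ contained in $O$. At most $b=20m^9$ vertices are marked.

A *block* of a cyclic sequence consists of $3m$ consecutive unmarked vertices with no gap. It is *isolated* if no vertex of the sequence outside it is close to its middle third. A *shortcut* is a cyclic sequence of at least $m$ distinct unmarked vertices of $O$ with at most two gaps, each in $D(\ell)+D(\ell)$. We claim that $O$ or some shortcut has an isolated block.

Suppose first that there is a shortcut, and take a shortest one. Its length exceeds $20m$, since otherwise it would be an unmarked member of $\mathcal W$. So it has a block. If an outside vertex were close to the middle third, the resulting chord would split the shortcut into two shorter cyclic sequences, each of length at least $m$. One of them would have at most two gaps, a contradiction.

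Now suppose that there is no shortcut and that $O$ has no isolated block. The marks and gaps divide $O$ into at most $b+2$ unmarked paths. Since $\ell\ge(m-1)^{20}$, the longest of these, $I$, contains more than $2b+2$ disjoint blocks. Each block has an outside vertex close to its middle third.

None of these outside vertices is in $I$, as that would give a shortcut with one gap. So two of them lie in the same unmarked path, or are the same marked vertex. This gives a shortcut with two gaps or one gap respectively. The claim follows.

Take an isolated block, and go round the sequence from its last vertex to its first. Let $z'$ be the first later vertex that is close to the first third. Let $z''$ be the last vertex before $z'$ that is close to the last third. No vertex of the set $K$ strictly between $z''$ and $z'$ is close to the block.

The block contains a path $\beta$, with length in $[m,3m]$, from a vertex close to $z'$ to a vertex close to $z''$. This path is unmarked and hence light. Its ends are also linked by jumps and by runs inside $K$, and $\kappa(K,\beta)\le1$. By Lemma 3, the probability of such a structure with $\beta$ starting at $0$ is at most
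$$C\,\mathbf E|R(0)|\,\big((2m/3)^{-40A}+n^{-0.999}\big).$$
Applying (6) proves (a).

**Proof of (b).** If a tangle has a tight pair with $j-i\ge m/4$, it contains a circuit of length greater than $m/4$. Otherwise cut its stretch of non-free edges into at least $m^8$ disjoint paths of length $m$. Each of these is itself a tangle. Part (a), (6) and (7) now give (b).

Knots of length $s>s_0$ are tangles. So by (6), for $s\le3M$ and $j\le7$,
$$\sum_{x_1,\dots,x_j}\Pr(0,x_1,\dots,x_j\text{ lie on a vacant knot of length }s)\le s^C(s^{-A/30}+n^{-0.997}).\tag{8}$$
The sum of these bounds over $s$, even with an extra factor $s$, is at most $d^{-20}$.

**Proof of (c).** Consider a regular path counted by $\sigma_i$. Let $e_i$ be the contribution of paths having a knot of length at least $\ell_i/100$. It vanishes if $\ell_i\ge M$. Otherwise cut at both ends of that knot. Lemma 3, (5), (H) and (8) give $\|e_i\|_1\le\frac12(\ell_i^{-A/40}+n^{-0.996})$.

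In any other path, the knots meeting the middle fifth have total length at least $\ell_i/6$. Removing any one of them leaves two paths with lengths in $[\ell_{i-3},\ell_i)$. Put $\bar\sigma=\sigma_{i-1}+\sigma_{i-2}+\sigma_{i-3}$. Weighting each knot by its length and applying Lemma 3, we obtain
$$\sigma_i\le\Pi_i*\bar\sigma*P*\bar\sigma+e_i,\qquad\|\Pi_i\|_1\le\frac{C(2d)^2(p+d^{-20})}{\ell_i}\le\frac{Cd}{\ell_i},\tag{9}$$
with $\Pi_i$ symmetric.

Write $\bar\sigma=\bar\sigma'+\bar\sigma''$ by induction, and set
$$\sigma_i'=\min\big(\sigma_i,\ \Pi_i*P*\bar\sigma'*(\bar\sigma'+2\bar\sigma'')\big).$$
By (H), $\|\bar\sigma\|_1\le3\min(d^{-0.98}\ell_i,\chi)$. Lemma 5 and (9) therefore give
$$\begin{aligned}
\|\sigma_i'\|_2&\le d^{-0.1}\|\bar\sigma'\|_2+Cd\,h_in^{-1/2},\\
\|\sigma_i'\|_\infty&\le Cd\,\ell_i^{-1}\|\bar\sigma'\|_2^2+d^{-1}\|\bar\sigma'\|_\infty,\\
\|\sigma_i''\|_1&\le Cd\,\ell_i^{-1}\|\bar\sigma''\|_1^2+\|e_i\|_1.
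\end{aligned}$$
Since $d$ is large in terms of $A$, these inequalities close the induction.

**Proof of (d).** Now (4) gives $\|\sigma_i\|_1\le e^{-\ell_i}$ for $s_0\le\ell_i\le d^{1/4}$. We may therefore start the last recursion with $\sigma_i'=0$, and then $\sigma_i'=0$ for all later $i$. Sum the $O(\log n)$ bounds on $\|\sigma_i''\|_1$, and use (4) for shorter paths. ∎

### 4.3 Paths through given vertices

Assume (H) and $\chi\le n^{1/3}$. Put
$$T=\delta+2dP*\tau,\qquad T^+=2dP*\sum_{\ell_i\ge M/10}\sigma_i,\qquad\zeta=\frac\chi n+n^{-0.99}.$$
By (4),
$$T\le2\sum_{t\le2s_0}2^tP^t+T',\qquad\text{where }T'=2dP*\sum_{\ell_i\ge s_0}\sigma_i.$$
For $\ell_i\le M$ use $\|\sigma_i*g\|_2^2\le2\|\sigma_i\|_1\|\sigma_i\|_2$, and for $\ell_i>M$ use $\|\sigma_i*g\|_2\le2L\|\sigma_i\|_2$. Lemma 6(c) then gives $\|T'*g\|_2\le d^{-20}$. Together with (1) and the other bounds in Lemma 6(c), this yields
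$$\|T\|_1\le3\chi/p,\qquad\|T*g\|_2\le C,\qquad\|T^+\|_\infty\le C_d\zeta.\tag{10}$$

Let $\tau(x_0,\dots,x_k)$ be the probability that a vacant regular path from $x_0$ to $x_k$ visits the $x_j$ in order. The $x_j$ need not be distinct. Call the stretch from $x_{j-1}$ to $x_j$ *long* if it has at least $M/4$ edges.

**Lemma 7.** *For $k\le5$ there is $\Pi\ge0$ on $\mathbb T^k$, with $\|\Pi\|_1\le Cp$, such that*
$$\tau(x_0,\dots,x_k)\le\sum_{z_1,\dots,z_k}\Pi(z)\prod_{j=1}^kT(x_j-x_{j-1}-z_j).\tag{11}$$
*If some stretches are required to be long, their factors $T$ may be replaced by $T^+$. Moreover, for $v\ne0$,*
$$\sum_y\tau(0,v,y)\le C\chi\psi(v),\qquad\psi=\sum_{t=1}^{2s_0}2^tP^t+\psi',\tag{12}$$
*where $\psi'\ge0$ is symmetric and $\|\psi'*g\|_2\le d^{-10}$.*

*Proof.* Cut at the ends of the knots containing the $x_j$, and apply Lemma 3 and (5). By (8), each of these knots has total weight at most $2p$. The passage from one to the next has weight $2dP*T$. For a long stretch this passage contains at least $M/5$ vertices, and has weight $2dP*T^+$. For two consecutive $x_j$ in the same knot, use $\delta\le T$. Since $2dp\le2$, this gives (11).

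For (12), cut only at the ends of the knot containing $v$. This gives $Cp\|T\|_1\,T*(\delta+\Pi')(v)$, where $\|\Pi'\|_1\le d^{-15}$. ∎

**Lemma 8.** *Let $W=\sum_x|\mathcal C(x)|$.*

*(a) If $0\in\Lambda\subseteq\mathbb T$, then $\mathbf E(|\mathcal C|\mid\Lambda\text{ vacant})\le C|\Lambda|^2(\chi/p)\log^2d$.*

*(b) $\mathbf E|\mathcal C|^2\le C_d\chi^3$.*

*(c) For $0<\eta\le1$, $\ \mathbf EW^2\le e^\eta(n\chi)^2+C_d\eta^{-2}n\chi^5$.*

*(d) The probability that some vacant path from $0$ is irregular is at most $C_d\chi\zeta$.*

*Proof.* We repeatedly bound the indicator that a sum of values of $g$ is large by a multiple of the *square* of that sum. This matters because $\|g\|_2$ is bounded and $\|g\|_1$ is not.

(a) Given a regular path from $0$ to $y$, take its shortest final segment $\beta$ with $\kappa(\Lambda,\beta)\ge1$. This overlap is at most $1+\log(1/p)$. Hence $\beta$ stays vacant with probability at least $p/e$ when the obstacles meeting $\Lambda$ are restored. By (3), the expectation is at most
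$$\frac{C\log^2d}p\sum_{a,a'\in\Lambda}\ \sum_{b,b',y}g(a-b)g(a'-b')\,\tau(b,b',y).$$
Now use (10) and (11).

For (b) and (c), let $H$ stand for any nonnegative function with $\|T*H\|_\infty\le C_d$. Suppose a regular path has two marked vertices, joined by factors $g$ to vertices $a,a'$ of another path. Suppose also that $f\le2$ of its ends are summed over, and that it is otherwise cut off at its outermost marks. By (10) and (11), summing out this path leaves a factor $C_d\chi^fH(a-a')$.

Now suppose a regular path has $r\in\{1,2\}$ pairs of marks, each weighted by such an $H$, and $f$ ends that are summed over. Up to translation, its total weight is at most
$$C_d\chi^{r-1+f}.\tag{13}$$
Indeed, for $r=2$ let $a,b,c$ be the three successive differences between marks. The weight is $H(a)H(c)$, $H(b)H(a+b+c)$ or $H(a+b)H(b+c)$. In each case two of the three factors $T$ in (11) can be summed against one $H$ each.

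(b) Given regular paths $\alpha,\beta$ from $0$, replace $\beta$ by its shortest final segment having overlap at least $1$ with $\alpha$. Apply Lemma 3 and square (3). Summing out the segment gives $C_d\chi H$, and (13) gives $C_d\chi^2$ for $\alpha$.

(c) Pairs of regular paths $\alpha,\beta$ with $\kappa(\alpha,\beta)\le\eta$ contribute at most $e^\eta(n\chi)^2$, by Lemma 3. Otherwise let $\beta_1$ be the shortest initial segment of $\beta$ with $\kappa(\alpha,\beta_1)>\eta$. Let $\beta_2$ be the shortest final segment with $\kappa(\alpha\cup\beta_1,\beta_2)\ge2$. The total overlap of $\alpha,\beta_1,\beta_2$ is at most $C_d$, so Lemma 3 applies.

If $\kappa(\alpha,\beta_2)\ge1$, sum out $\beta_1$ and $\beta_2$, and apply (13) to $\alpha$ with $r=f=2$. Otherwise $\kappa(\beta_1,\beta_2)\ge1$. Then sum out $\alpha$ and $\beta_2$, and apply (13) to $\beta_1$ with $r=2$, $f=1$. Each case gives $C_d\eta^{-2}n\chi^5$.

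(d) Take a shortest irregular vacant path from $0$. Removing its last vertex leaves a regular path $\gamma$.

If the condition on knots fails, the last knot has length in $[M/100,2M]$. Its overlap with the preceding part is at most $C_d$. By Lemma 3 and (8), this case has probability at most $C_d\chi n^{-0.99}$.

Otherwise (2) gives $\sum_{j-i\ge M}g(\gamma_j-\gamma_i)\ge c_d$. Square this sum and use (11). The stretch from $0$ to the first of the four marks gives $C_d\chi$.

If the two pairs are nested or crossing and the middle stretch is long, the remaining sum is at most $C_d\zeta\|T*g\|_2^2$. In every other case both outer stretches between marks are long. The remaining sum is then at most $C_d\chi(\zeta L)^2\le C_d\zeta$. ∎

## 5 The evolution of $\Gamma(t)$ on the torus

### 5.1 Estimates of $\chi$

**Lemma 9.** *There is $\varepsilon_d\in(0,1)$ such that, if (H) holds and $\chi\le\varepsilon_dn^{1/3}$, then*
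$$c\,d^{0.99}\chi^2\le-\partial_u\chi\le C_d\chi^2.$$

*Proof.* Russo's formula gives
$$-\partial_u\chi=\sum_y\mathbf E\big(\nu(e\text{ meets every vacant regular path from }0\text{ to }y);\ y\in\mathcal C\big).$$
This is at most $\sum_{v,y}\tau(0,v,y)\le C_d\chi^2$. It is also at least $\chi$, so we may assume that $\tilde\chi:=\chi/p\ge10$.

Let $\mathrm{Cut}(x,y)$ be the set of vertices lying on every vacant path from $x$ to $y$. By translation invariance,
$$-\partial_u\chi\ge\sum_{x,y}\mathbf E\big(\nu(e\cap\mathrm{Cut}(x,y)=\{0\});\ y\in\mathcal C(x)\big).\tag{14}$$
We construct many pairs that contribute to this sum. Write $\mathbf E^0$ for expectation given that $0$ is vacant.

**Two arms.** A regular path $\gamma$ from $0$ with at least one edge is *tame* if $\mathcal E(\gamma)\le\theta$ and $\sum_{j\ge1}g(\gamma_j)\le1/200$. By (11) and (12), regular paths violating one of these inequalities reach on average at most
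$$C_d\chi^2\zeta L+C\tilde\chi\langle g,\psi\rangle\le\tilde\chi/4$$
vertices. So vacant tame paths reach at least $\tilde\chi/2$ vertices on average under $\mathbf E^0$.

A *left path* is a path from $0$ whose first step is along one of the first $\lceil d^{0.99}\rceil$ axes. Let $X$ be the number of ends of vacant tame left paths, truncated at $b=C_d\chi^2$. By symmetry and Lemma 8(b), we can choose the constant in $b$ so that
$$\mathbf E^0X\ge d^{-0.01}\tilde\chi/8.$$

For $1\le r\le M$, let $S_r$ be the set of ends of vacant regular left paths with $r$ edges. For a path $\beta$ from $0$, put $\Phi_\beta(s)=\sum_{j\ge1}g(s-\beta_j)$. Call $\beta$ *admissible* if it is vacant and tame, and
$$\Phi_\beta(s)\le\theta r^{-2}\qquad\text{for all }r\le M\text{ and }s\in S_r.$$
Let $Y$ be the number of ends of admissible paths. We claim that
$$\mathbf E^0(XY)\ge c\,d^{-0.01}\tilde\chi^2.\tag{15}$$

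Expose the obstacles that meet the possible first steps of left paths, the sets $S_r$, and the neighbours of the $S_r$. Let $\mathcal G$ be this information, and $U$ the union of the exposed obstacles. Given $\mathcal G$, both $X$ and $Y$ are decreasing in the remaining obstacles. Hence $\mathbf E^0(XY)\ge\mathbf E^0(X\,\mathbf E^0(Y\mid\mathcal G))$.

The remaining obstacles are dominated by a fresh process in which $0$ is vacant. So by (12),
$$\mathbf E^0(Y\mid\mathcal G)\ge\frac{\tilde\chi}2-C\tilde\chi\Big(\sum_{v\in U}\psi(v)+\sum_{r\le M}\frac{r^2}\theta\sum_{s\in S_r}g*\psi(s)\Big).$$

Multiply the bracket by $X$ and take expectations. By Harris's inequality, we may replace the number of obstacles through two given vertices by its mean. The obstacles through first steps contribute at most
$$Cd^{0.99}\log d\cdot(P*g*\psi)(0)\,\mathbf E^0X\le Cd^{-0.01}\log d\cdot\mathbf E^0X.$$
With $f=(\delta+2dP)*g*\psi$, everything else contributes at most
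$$C\log d\sum_{r\le M}r^2\,\mathbf E^0\Big(X\sum_{s\in S_r}f(s)\Big).$$

For $r\le2s_0$, sum over the paths to $s$ and use (4) and Lemma 8(a). The expectation is at most $Cr^22^r\tilde\chi\log^2d\cdot(P^r*f)(0)$. By (1) and (2), these terms contribute at most $C\tilde\chi d^{-1}\log^3d$ in total.

For $r>2s_0$, expose only what is needed to determine $S_1,\dots,S_r$, and apply Lemma 8(a) to the examined set. Bounding its size as in (6), the expectation is at most $\tilde\chi r^C(\|\sigma_i\|_2\|f\|_2+e^{-r})$, where $r+1\in[\ell_i,\ell_{i+1})$. Since $\|f\|_2\le Cd$, Lemma 6(c) shows that these terms contribute at most $\tilde\chi/d$. This proves (15).

**Distant contacts.** Call $y$ *spoilt* if there are an admissible path $\beta$ to $y$ and a vacant left path $\alpha$ such that $\alpha$ is irregular or $\sum_{i>M}\Phi_\beta(\alpha_i)>\theta$.

Choose $\alpha$ as short as possible. The sum of $\Phi_\beta$ over its interior vertices is then at most $3\theta$. So $\kappa(\alpha,\beta)\le C_d$, and Lemma 3 lets us treat the two paths as independent.

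Irregular $\alpha$ account for at most $C_d\chi^2\zeta$ spoilt vertices on average, by Lemma 8(d). For regular $\alpha$, square the sum $\sum_{i>M}\Phi_\beta(\alpha_i)$. The stretch from $0$ to the first mark of $\alpha$ is long, so summing out $\alpha$ leaves a factor $C_d\zeta H$ on the two marks of $\beta$. By (13) we again get $C_d\chi^2\zeta$.

Let $\mathcal B$ be the event that $0$ lies on a vacant knot with length in $[M/100,2M]$. Expose $B(0,2M)$ and use Lemma 8(a), (6) and (8). This gives $\mathbf E(|\mathcal C|;\mathcal B)\le C_d\chi^2\zeta$.

Consider the pairs $(x,y)$ such that $x$ ends a vacant tame left path $\alpha$, $y$ ends an admissible path $\beta$, $y$ is not spoilt, and $\mathcal B$ fails. Since $X\le b$, (15) shows that their expected number is at least
$$c\,p\,d^{-0.01}\tilde\chi^2-C_d\,b\,\chi^2\zeta\ge c\,d^{0.99}\chi^2-C_d\chi^2\Big(\frac{\chi^3}n+\chi^2n^{-0.99}\Big).$$
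If $\varepsilon_d$ is small, the second term is at most half the first.

For such a pair, every vacant left path $\alpha'$ has $\sum_{i\ge1}\Phi_\beta(\alpha_i')\le3\theta<1$, and so avoids $y$. Hence $0\in\mathrm{Cut}(x,y)$.

The path formed by $\alpha$ and $\beta$ has $\mathcal E\le5\theta$. If it had a knot of length at least $M/100$, some subpath would be a knot with length in $[M/100,2M]$. As $\alpha$ and $\beta$ are regular, that subpath would contain $0$, and $\mathcal B$ would occur. So $y\in\mathcal C(x)$.

Finally, tameness gives $\nu(e\cap\mathrm{Cut}(x,y)=\{0\})\ge1-20/100$. The lemma follows from (14). ∎

**Lemma 10.** *Let $\lambda=0$. There is $u_N\in(\log d,\frac32\log d)$ such that, for $0\le\varepsilon\le1$, condition (H) holds at $u_N+\varepsilon$ and*
$$\frac{c_d}{n^{-1/3}+\varepsilon}\le\chi(u_N+\varepsilon)\le\min\Big(\varepsilon_dn^{1/3},\frac{C_d}{\varepsilon}\Big).$$

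*Proof.* We first show that $\chi(u,\lambda)\le\varepsilon_dn^{1/3}$ implies (H), for every $u\le2\log d$ and every $\lambda$.

Suppose that both hold at $(u,\lambda)$. By monotonicity they hold on $[u,u+1]$. Integrating Lemma 9 gives $\chi(u+1/\ell,\lambda)\le Cd^{-0.99}\ell$. A vacant path of length at most $\ell$ survives this increase in $u$ with probability at least $1/e$. So $\chi_\ell(u,\lambda)\le\frac12d^{-0.98}\ell$ for all $\ell$.

Thus the continuous function $\lambda\mapsto d^{0.98}\max_\ell\chi_\ell/\ell$ avoids $(\frac12,1]$ as long as $\chi\le\varepsilon_dn^{1/3}$. At $\lambda=2\log d$, counting paths gives $\chi\le2d^{-2}$. Decreasing $\lambda$ from there proves the implication.

At $u=\frac32\log d$, Lemma 6(d) now shows that $\chi$ avoids $(1,\varepsilon_dn^{1/3}]$ for every $\lambda$. Hence $\chi\le1$ at $\lambda=0$.

Next take $u=\log d$ and $\lambda=0$, so that $p=1/d$. Put $t=\lfloor d^{1/4}\rfloor$, and let $x$ have $t$ coordinates equal to $\pm1$ and the rest zero. There are $t!$ shortest paths from $0$ to $x$. For any one of them, $\gamma$, decomposing the others into detours gives
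$$\sum_{\gamma'}p^{|\gamma'\setminus\gamma|}\le\Big(1+\sum_{j=2}^tj!\,p^{j-1}\Big)^t\le2.$$
By (4) and the second moment method, one of these paths is vacant with probability at least $t!\,p^{t+1}/4$. Summing over $x$ gives $\chi_{t+1}\ge2^tp/8$. So (H) fails, and therefore $\chi>\varepsilon_dn^{1/3}$.

Define $u_N$ by $\chi(u_N)=\varepsilon_dn^{1/3}$, and integrate Lemma 9. ∎

### 5.2 Proof of Theorem 1

Let $\lambda=0$. Write $\Gamma_x$ for the vacant component of $x$ in the Poisson model, and $\Gamma_{\max}$ for the largest one. By Lemmas 8(d) and 10, for $0<\varepsilon\le1$,
$$\Pr\nolimits_{u_N+\varepsilon}(|\Gamma_0|\ge j)\le C_d\Big(\frac1{\varepsilon j}+\frac1{\varepsilon^2n}+\frac{n^{-0.99}}\varepsilon\Big).\tag{16}$$

**The tail at $u_N$.** Explore $\Gamma_0$ until it is exhausted or $j$ of its vertices have been found. This examines at most $1+2d\min(|\Gamma_0|,j)$ vertices. Each step reveals a Poisson process on a set of $\nu$-measure at most $1$. By the chain rule, the relative entropy of the exploration at $u_N$ with respect to that at $u_N\pm\varepsilon$ is at most
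$$I=\varepsilon^2\big(1+2d\,\mathbf E_{u_N}\min(|\Gamma_0|,j)\big).$$
Relative entropy bounds squared Hellinger distance, so
$$\Big|\Pr\nolimits_{u_N}(|\Gamma_0|\ge j)^{1/2}-\Pr\nolimits_{u_N\pm\varepsilon}(|\Gamma_0|\ge j)^{1/2}\Big|^2\le I.\tag{17}$$

Let $F=\max_{j\le n^{2/3}}\sqrt j\,\Pr_{u_N}(|\Gamma_0|\ge j)$. Then $\mathbf E_{u_N}\min(|\Gamma_0|,j)\le2F\sqrt j$ in this range. Taking $\varepsilon=1/(4\sqrt{dj})$ in (16) and (17) gives $F\le C_d+F/2$. So $F\le C_d$. Applying (17) again, we obtain
$$\Pr\nolimits_{u_N-\varepsilon}(|\Gamma_0|\ge j)\le C_d(j^{-1/2}+\varepsilon^2j^{1/2})\qquad(j\le n^{2/3},\ 0\le\varepsilon\le1).\tag{18}$$

**Upper bounds.** Let $n^{-1/3}\le\varepsilon\le1$ and $j=\lfloor\varepsilon^{-2}\rfloor$. By (18),
$$\mathbf E_{u_N-\varepsilon}|\Gamma_{\max}|\le j+n\Pr\nolimits_{u_N-\varepsilon}(|\Gamma_0|\ge j)\le C_d\,\varepsilon n.\tag{19}$$
Also $\Pr(|\Gamma_{\max}|\ge j)\le(n/j)\Pr(|\Gamma_0|\ge j)$. So for fixed $a,\eta>0$, (16) gives
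$$\Pr\nolimits_{u_N+an^{-1/3}}(|\Gamma_{\max}|\ge\eta n^{2/3})\le C_d\Big(\frac1{a\eta^2}+\frac1{a^2\eta}\Big)+o(1).\tag{20}$$

**Lower bound.** Let $u=u_N+an^{-1/3}$ with $a\ge1$ fixed. Lemma 8(c) with $\eta=1/a$, Lemma 10 and Chebyshev's inequality give $\Pr(W<n\chi/2)\le C_d/a$.

If $|\Gamma_{\max}|<j$, then $W\le\sum_x\min(|\Gamma_x|,j)$. By (18) and monotonicity, this sum has mean at most $C_dn\sqrt j$. Since $\chi\ge c_dn^{1/3}/a$, for $0<\eta\le1$ we get
$$\Pr\nolimits_{u_N+an^{-1/3}}(|\Gamma_{\max}|<\eta n^{2/3})\le C_d\big(a^{-1}+a\sqrt\eta\big).\tag{21}$$
By monotonicity the same bound holds at every smaller $u$. It can be made arbitrarily small by taking first $a$ large and then $\eta$ small.

**Return to the walk.** Put $t^*=a_Nu_Nn/2$. Let $|t-t^*|\le n^{3/4}$, and put $u^\pm=2t/(a_Nn)\pm n^{-1/3}$. By transitivity we may start the walk at a uniform vertex.

Let $J^\pm=\lfloor(2t\pm n^{0.6})/L\rfloor$. With probability $1-o(1)$, the lazy walk makes its $t$-th real move between times $(J^-+1)L$ and $(J^++1)L$. The number of loops at level $u$ is Poisson with mean $a_Nun/L$. So with probability $1-o(1)$ there are at most $J^-$ loops at level $u^-$, and at least $J^+$ at level $u^+$.

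By (18), the components of size at least $n^{1/2}$ at level $u^-$ have expected total size $O(n^{3/4})$. Hence, with probability $1-o(1)$, their total size is at most $n^{0.9}$, and an independent stationary walk of $L$ steps misses them. Lemma 2 now gives, for all $j\ge n^{1/2}$,
$$\Pr\nolimits_{u^+}(|\Gamma_{\max}|\ge j)-o(1)\le\Pr(|C_1(t)|\ge j)\le\Pr\nolimits_{u^-}(|\Gamma_{\max}|\ge j)+o(1).$$

Recall that $|C_1(t)|$ is nonincreasing in $t$. Part 3 follows from (19), part 2 from (20), and part 1 from (19) and (21). Finally, part 1 and the theorem of [11] quoted in the introduction force $t^*/n\to u_*$. ∎
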